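\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}

\title{Distance functions and regularity for the\\ complex Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{Setting}[thm]{Setting}
\newtheorem*{rmk}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $\det(u_{i\bar j})=f$ with $f$ positive and continuous. Assuming $u\in C^{1,\alpha}$ for some $\alpha>1-2/n$, we prove that $u\in W^{2,p}$ for all finite $p$, and that $u\in C^{2,\gamma}$ if $f\in C^\gamma$. The threshold is sharp. On compact K\"ahler manifolds the same conclusions hold for every bounded solution. The proof adapts Yang Li's exponential integrability estimate for distance functions.
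\end{abstract}

\section{Introduction}

We are concerned with weak solutions of the complex Monge-Amp\`ere equation whose right hand side need not be differentiable. Our standing assumptions are:

\begin{Setting}\label{Setting}
Let $\Omega\subset\C^n$ be open, with $n\geq2$. Let $u$ be a continuous plurisubharmonic (psh) function on $\Omega$, which solves
\begin{equation}\label{MA}
\det(u_{i\bar j})=f
\end{equation}
in the sense of Bedford and Taylor \cite{BT}, where $f$ is positive and continuous. Fix a smooth radial mollifier $\chi\geq 0$ supported in the unit ball, and write $u_\rho=u*\chi_\rho$ for the mollification at scale $\rho$. We assume that, locally uniformly as $\rho\to0$,
\begin{equation}\label{hyp}
u_\rho-u=o(\rho^{\beta_0}),\qquad \beta_0=2-2/n.
\end{equation}
\end{Setting}

\begin{eg}\label{example}
Condition (\ref{hyp}) holds if $u\in C^{1,\alpha}$ with $\alpha>1-2/n$. For $n=2$ it holds if $u\in C^1$. It just fails for B\l ocki's version \cite{Blocki} of the Pogorelov example,
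\[
u=(1+|z_1|^2)(|z_2|^2+\dots+|z_n|^2)^{1-1/n},\qquad f=(1-\tfrac1n)^n(1+|z_1|^2)^{n-2}.
\]
Here $u_\rho-u=O(\rho^{\beta_0})$ and $f$ is smooth and positive, but $u$ is singular along a line.
\end{eg}

For the real Monge-Amp\`ere equation, Caffarelli \cite{Caffarelli} proved that strictly convex solutions are $W^{2,p}$ when $f$ is continuous, and $C^{2,\gamma}$ when $f$ is $C^\gamma$. The threshold $1-2/n$ for strict convexity goes back to Urbas \cite{Urbas}. The complex results have required more. For $f\in C^\gamma$, the solution is $C^{2,\gamma}$ if $u\in C^{1,1}$ (Dinew-Zhang-Zhang \cite{DZZ}), if $\Delta u$ is bounded (Y. Wang \cite{YWang}), or if $u\in C^{1,\alpha}$ with $\alpha$ close enough to $1$ in terms of $n$ and $\gamma$ (Li-Li-Zhang \cite{LLZ}). B\l ocki and Dinew \cite{BD} treat $u\in W^{2,p}$ with $p>n(n-1)$, for $f\in C^{1,1}$. On compact K\"ahler manifolds, Chen and He \cite{CH} weakened the smoothness assumption in Yau's theorem \cite{Yau} to $\log f\in W^{1,p}$ with $p>2n$. To our knowledge, two questions have remained open: whether the threshold of Urbas holds in the complex case, and whether Caffarelli's theorems hold on compact K\"ahler manifolds.

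Both questions reduce to a property of $u$ at small scales. We say that $u$ is \textbf{flat} at $x_0$ if for every $\eta>0$ there are a complex affine isomorphism $L$ with $L(0)=x_0$ and $L(B_1)\subset B(x_0,\eta)\cap\Omega$, a number $s>0$, and a pluriharmonic function $h$ on the unit ball $B_1$, such that $\tilde u=s^{-2}u\circ L-h$ satisfies
\begin{equation}\label{flat}
\big|\tilde u-|z|^2\big|\leq\eta,\qquad |\det(\tilde u_{i\bar j})-1|\leq\eta\qquad\text{on }B_1.
\end{equation}
No bound on the eccentricity of $L$ is required. The small perturbation theorems of Savin \cite{Savin} and Cheng-Xu \cite{CX} essentially contain

\begin{thm}\label{regularity}
Let $u$ be a continuous psh solution of (\ref{MA}), with $f$ positive and continuous. Suppose $u$ is flat at every point. Then
\begin{enumerate}
\item $u\in W^{2,p}_{loc}$ for every $p<\infty$.
\item If $f$ is locally Dini continuous, then $u\in C^2$.
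\item If $f\in C^\gamma_{loc}$ with $0<\gamma<1$, then $u\in C^{2,\gamma}_{loc}$. If $f$ is smooth, then so is $u$.
\end{enumerate}
\end{thm}

Our main result supplies the hypothesis.

\begin{thm}\label{main}
In Setting \ref{Setting}, the solution $u$ is flat at every point. Hence all the conclusions of Theorem \ref{regularity} hold.
\end{thm}

On a compact manifold, condition (\ref{hyp}) turns out to be automatic, and we obtain

\begin{thm}\label{compact}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\geq2$. Let $\phi$ be a bounded $\omega$-psh solution of $(\omega+\ddb\phi)^n=f\omega^n$, with $f$ positive and continuous. Then $\phi\in W^{2,p}(X)$ for all $p<\infty$. If $f$ is Dini continuous then $\phi\in C^2(X)$, and if $f\in C^\gamma(X)$ with $0<\gamma<1$ then $\phi\in C^{2,\gamma}(X)$.
\end{thm}

\begin{rmk}
By Example \ref{example}, one cannot replace $o$ by $O$ in (\ref{hyp}), even for smooth $f$. In $\C^2$, for instance, $C^1$ solutions of $\det(u_{i\bar j})=1$ are smooth, while Lipschitz solutions need not be.
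\end{rmk}

The difficulty is that a psh function has no evident substitute for the convex sections used in \cite{Caffarelli}. We use geodesic balls instead. At each scale we approximate $u$ by the potential of a K\"ahler metric with a lower Ricci bound. On smaller and smaller balls, such a metric gets closer to a constant Hermitian form. After a few scales it no longer approximates $u$ well enough, and we must pass to the next metric. The balls of the two metrics then have to be compared, although both may be highly collapsed.

For this we use the method of Yang Li \cite{Li}, devised to bound the diameter of fibres in collapsing Calabi-Yau manifolds. It has two steps. First, the squared gradient of a K\"ahler distance function is at most the trace of the metric, which satisfies a Morrey bound for potential theoretic reasons. The John-Nirenberg inequality then makes the distance exponentially integrable. Second, Ricci comparison geometry disposes of the small exceptional set. In \cite{Li} the background is a fixed Fubini-Study metric. Our version (Theorem \ref{expint}) takes the next approximating metric as the background, and its constants depend only on the dimension. Other relations between potentials and distance functions are developed in \cite{Li0}\cite{LTZ}\cite{GSS1}\cite{GSS2}.

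\section{Outline: reduction to flatness}

In this section we prove Theorem \ref{regularity}, construct the approximating metrics, and deduce Theorem \ref{compact} from Theorem \ref{main}.

We write $B(x,R)$ for Euclidean balls, $B_R=B(0,R)$, and $D^2$ for the real Hessian. A smooth strictly psh function $v$ defines the K\"ahler metric $g=(v_{i\bar j})$, with geodesic balls $B_g(x,r)$, Laplacian $\Delta_g=g^{i\bar j}\partial_i\partial_{\bar j}$, and $\Ric(g)_{i\bar j}=-\partial_i\partial_{\bar j}\log\det g$. We will often use that $u_\rho\geq u$, and that
\begin{equation}\label{mollify}
v_\rho(x)-v(x)\leq C(n)\rho^2\sup_{B(x,\rho)}\sum_i v_{i\bar i}.
\end{equation}
We also need the following standard facts.

\begin{prop}\label{background}\cite{CKNS}\cite{BT}\cite{GZ}
\begin{enumerate}
\item On a ball, the equation $\det(v_{i\bar j})=G(z,v)$ with smooth boundary data has a strictly psh solution, smooth up to the boundary, provided $G$ is smooth, positive and nondecreasing in $v$.
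\item Continuous psh functions satisfy the comparison principle. Moreover, if $u_1,u_2$ have continuous densities $f_1,f_2$ on a closed ball $B$ of radius $R$, then
\[
\sup_B|u_1-u_2|\leq\sup_{\partial B}|u_1-u_2|+R^2\sup_B|f_1^{1/n}-f_2^{1/n}|.
\]
\item If $u$ solves (\ref{MA}) and $f\geq a$ for a constant $a$, then $\det((u_\rho)_{i\bar j})\geq a$.
\end{enumerate}
\end{prop}

\subsection{Small perturbations}

\begin{prop}\label{perturb}
\begin{enumerate}
\item (Cheng-Xu \cite{CX}) For each $p<\infty$ there is $\eta>0$, such that any continuous psh function $\tilde u$ satisfying (\ref{flat}) has $\|\tilde u\|_{W^{2,p}(B_{1/2})}\leq C(n,p)$.
\item (Savin \cite{Savin}) For each $\delta>0$ there is $\eta_1(\delta)>0$ with the following property. Suppose $w$ is smooth and psh on $B_1$, and $\det(w_{i\bar j})$ is a constant within $\eta_1$ of $1$. If $|w-|z|^2-l|\leq\eta_1$ for some affine function $l$, then $\|w-|z|^2-l\|_{C^5(B_{1/2})}\leq\delta$.
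\end{enumerate}
\end{prop}

In item 2, Savin's theorem gives a $C^{2,\alpha}$ bound, and the stated form follows by Schauder estimates and interpolation.

\begin{proof}
(Thm. \ref{regularity}) Item 1 is immediate. For the others we follow X.-J. Wang's proof of the Schauder estimates \cite{XJWang}. Let $\tilde u$ be as in (\ref{flat}), with density $\tilde f$. Put $r_k=4^{-k-1}$. Since $L$ has Lipschitz constant at most $\eta$, the function $\tilde f$ has a positive modulus of continuity $\varpi$, for which $\sum_k\varpi(r_k)$ is as small as we like when $\eta$ is small.

Fix $x\in B_{1/2}$. Prop. \ref{background} gives smooth psh functions $w_k$ on $B(x,r_k)$ with
\[
\det((w_k)_{i\bar j})=\tilde f(x),\qquad |w_k-\tilde u|\leq C\varpi(r_k)r_k^2.
\]
Fix a small $\delta=\delta(n)$, and let $\eta_1=\eta_1(\delta)$. We claim that for small $\eta$,
\begin{equation}\label{induct}
|D^2(w_k-|z|^2)|\leq\eta_1\qquad\text{on }B(x,r_{k+1}).
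\end{equation}
For $k=0$, Prop. \ref{perturb} gives the better bound $\eta_1/2$, and also $|D^3w_0|\leq C$. Suppose (\ref{induct}) holds up to $k$. After rescaling, Prop. \ref{perturb} applies to both $w_k$ and $w_{k+1}$ on $B(x,r_{k+1})$. On the half ball their difference therefore solves a uniformly elliptic linear equation, with coefficients bounded in $C^3$ after rescaling. Hence
\begin{equation}\label{differences}
|D^m(w_{k+1}-w_k)|\leq C\varpi(r_k)r_k^{2-m}\qquad\text{on }B(x,r_{k+2}),\quad 0\leq m\leq3.
\end{equation}
Summing the case $m=2$ gives (\ref{induct}) for $k+1$.

By (\ref{differences}), the quadratic Taylor polynomials of $w_k$ at $x$ converge to a polynomial $Q_x$. For $r_{k+2}<r\leq r_{k+1}$ we get
\[
\sup_{B(x,r)}|\tilde u-Q_x|\leq Cr^2\Big(\sum_{i\geq k}\varpi(r_i)+r+r\sum_{i<k}\frac{\varpi(r_i)}{r_i}\Big).
\]
The bracket tends to zero with $r$, and is $O(r^\gamma)$ when $\varpi(r)=O(r^\gamma)$. These bounds are uniform in $x$, so $\tilde u$ is $C^2$, respectively $C^{2,\gamma}$, on $B_{1/2}$. Higher regularity follows from Schauder theory.
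\end{proof}

\subsection{Approximation with a lower Ricci bound}

We regularize $u$ by an equation of the type used by Berman \cite{Berman} to approximate envelopes. What matters is that the error $\eps T$ in the potential is much smaller than the square $T$ of the Ricci scale.

\begin{lem}\label{approx}
Suppose $u$ is a continuous psh solution of (\ref{MA}) near the closure of $B=B(x,R)$, with $|\log f|\leq\eps\leq1/4$. Let $T>0$, and let $w$ be smooth and psh on $\bar B$ with $0\leq w-u\leq\eps T$. Then there is a smooth strictly psh function $v$ on $\bar B$, whose metric $g$ satisfies
\begin{equation}\label{approxbounds}
|v-u|\leq2\eps T,\qquad|\log\det g|\leq2\eps,\qquad\Ric(g)\geq-T^{-1}g.
\end{equation}
Moreover, on $B(x,R/2)$ we have the crude bounds
\begin{equation}\label{crude}
\tfrac12N^{1-n}I\leq g\leq NI,\qquad N=C(n)\Big(\sup_B|D^2w|+TR^{-2}\Big).
\end{equation}
\end{lem}

\begin{proof}
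Solve
\[
\det(v_{i\bar j})=e^{(v-w)/T}\quad\text{in }B,\qquad v=w\quad\text{on }\partial B.
\]
On the set $\{v>u+2\eps T\}$ we have $\det g>f$, and on $\{v<u-\eps T\}$ we have $\det g<f$. Both sets are relatively compact in $B$, so they are empty by the comparison principle. This gives the first two bounds in (\ref{approxbounds}). The third holds because $\Ric(g)=T^{-1}(w_{i\bar j}-g)$.

For (\ref{crude}) we use the argument of Bedford and Taylor \cite{BT}. By scaling we may assume $B=B_1$. By subtracting an affine function from $v$ and $w$, we may assume $Dw(0)=0$. Let $\Phi_a$, for $a\in B_1$, be automorphisms of the ball with $\Phi_a(0)=a$, smooth in $(a,z)\in B_1\times\bar B_1$. Put $V_a=v\circ\Phi_a$, $W_a=w\circ\Phi_a$ and $J_a=\log|\det\Phi_a'|^2$. Then
\[
\log\det((V_a)_{i\bar j})=T^{-1}(V_a-W_a)+J_a,\qquad V_a=W_a\text{ on }\partial B_1.
\]
Let $|a|\leq1/2$ and let $b$ be small. By the concavity of $\log\det$, the function
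\[\tfrac12(V_{a+b}+V_{a-b})-C(n)\big(\sup|D^2w|+T\big)|b|^2
\]
is a subsolution of this Dirichlet problem, so it is at most $V_a$. Evaluating at $z=0$ bounds $D^2v(a)$ from above. This gives $g\leq NI$, and the lower bound follows from $\det g\geq1/2$.
\end{proof}

\subsection{The compact case}

\begin{proof}
(Thm. \ref{compact}, assuming Thm. \ref{main}) By Ko\l odziej \cite{Kolodziej}, $\phi$ is continuous. We must check (\ref{hyp}) for the local potentials $u$ of $\omega_\phi=\omega+\ddb\phi$.

Let $0<\eps\leq1/4$, and choose a smooth function $F$ with $|F-\log f|\leq\eps$. Put $T_j=(2\eps)^jT_0$, where $T_0\leq1$ is small. For each $j$, choose a smooth $\omega$-psh function $w_j$ with $|w_j-\phi|\leq\eps T_j$ (see \cite{GZ}), and use the Aubin-Yau theorem to solve
\[
\omega_{v_j}^n=e^{F+(v_j-w_j)/T_j}\omega^n.
\]
As in Lemma \ref{approx}, the comparison principle gives $|v_j-\phi|\leq2\eps T_j$. Let $\Lambda_j=\sup_X\Tr_\omega\omega_{v_j}$. We claim that
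\begin{equation}\label{growth}
\Lambda_{j+1}\leq C_1\Lambda_j,\qquad\text{with $C_1$ independent of $\eps$ and $F$,}
\end{equation}
provided $T_0$ is small depending on $F$.

Write $v=v_{j+1}$, $w=w_{j+1}$ and $T=T_{j+1}$. The Aubin-Yau inequality states that
\[
\Delta_{\omega_v}\log\Tr_\omega\omega_v\geq-\frac{\Tr_\omega\Ric(\omega_v)}{\Tr_\omega\omega_v}-C_0\Tr_{\omega_v}\omega,
\]
where $C_0>0$ depends only on $\omega$. The equation bounds $\Tr_\omega\omega_v$ from below, and $\Tr_\omega\omega_w\leq\Tr_\omega\omega_v\cdot\Tr_{\omega_v}\omega_w$. So the right hand side is at least
\[
-C(F)-T^{-1}\Tr_{\omega_v}\omega_w-C_0\Tr_{\omega_v}\omega.
\]
Following P\u aun \cite{Paun}, we cancel the middle term by including $w$ in the test function
\[
Q=\log\Tr_\omega\omega_v+\frac{w-v}{T}+\frac{v_j-v}{T}-C_0v.
\]
Then
\[
\Delta_{\omega_v}Q\geq T^{-1}(\Tr_{\omega_v}\omega_{v_j}-2n)-C(F)-nC_0.
\]
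For small $T_0$, we get $\Tr_{\omega_v}\omega_{v_j}\leq2n+1$ at a maximum point of $Q$. Since $\omega_v^n\leq e^{6\eps}\omega_{v_j}^n$, we have $\omega_v\leq C(n)\omega_{v_j}$ at that point. As $|v_j-\phi|\leq T$, the oscillation of the last three terms of $Q$ is bounded independently of $\eps$, $F$ and $j$. This proves (\ref{growth}).

Now choose $\eps$ so that $C_1\leq(2\eps)^{-1/(2n)}$. Then $\Lambda_j\leq CT_j^{-1/(2n)}$, so (\ref{mollify}) gives
\[
u_\rho-u\leq C\big(T_j+T_j^{-1/(2n)}\rho^2\big).
\]
Taking $T_j$ comparable to $\rho^2$, we find $u_\rho-u=O(\rho^{2-1/n})$, which implies (\ref{hyp}).
\end{proof}

\section{Distance estimates}

In this section $C$ and $c$ denote positive constants \emph{depending only on $n$}. They may change from line to line.

\subsection{Exponential integrability}

Let $(U,g)$ be a connected K\"ahler manifold, usually incomplete, with distance function $d_{U,g}$. We say that $x\in U$ is \textbf{$r$-interior} if $B_g(x,1000r)$ is relatively compact in $U$. Averages $\fint$ over a geodesic ball are taken with respect to the volume form of the same metric.

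We recall some standard comparison geometry. The proofs are local, and no lower volume bound is involved.

\begin{prop}\label{toolbox}
Suppose $\Ric(g)\geq-r^{-2}g$, and let $x$ be $r$-interior. Call $B=B_g(z,s)$ admissible if $z\in B_g(x,50r)$ and $s\leq50r$.
\begin{enumerate}
\item (Bishop-Gromov) $\Vol(4B)\leq C\Vol(B)$ for admissible $B$.
\item (Segment inequality \cite{CC}) For admissible $B$ and continuous $\psi\geq0$,
\[
\fint_B\fint_B\Big(\inf_\gamma\int_\gamma\psi\Big)\leq Cs\fint_{2B}\psi,
\]
where $\gamma$ ranges over the minimal geodesics joining the two points.
\item (John-Nirenberg, see \cite{ABKY}) Write $\psi_B=\fint_B\psi$. If $\fint_B|\psi-\psi_B|\leq b$ for all admissible $B$, then $\fint_B\exp(|\psi-\psi_B|/(Cb))\leq C$ for $B=B_g(x,r)$.
\item (Mean value inequality \cite{LS}\cite{SC}) If $\psi\geq0$ and $\Delta_g\psi\geq-r^{-2}\psi$ on $B_g(x,r)$, then $\psi(x)\leq C\fint_{B_g(x,r)}\psi$.
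\item (Weak Harnack inequality, by Moser iteration \cite{SC}) If $s\leq r$, $a\geq 0$, and $\psi\geq0$ satisfies $\Delta_g\psi\leq a$ on $B_g(x,s)$, then
\[
\fint_{B_g(x,s/4)}\psi\leq C\Big(\inf_{B_g(x,s/4)}\psi+as^2\Big).
\]
\end{enumerate}
\end{prop}

Under the same Ricci bound, the Bochner formula gives
\begin{equation}\label{Bochner}
\Delta_g\log|\xi|_g^2\geq-pr^{-2}
\end{equation}
for any nowhere vanishing holomorphic $p$-form $\xi$.

The next theorem is our analogue of \cite[Thm. 3.1]{Li}. As there, nothing is assumed about the curvature of the metric whose distance is being estimated.

\begin{thm}\label{expint}
Let $U'\subset U$ be domains in $\C^n$. Let $v,v'$ be smooth strictly psh functions on $U$, with metrics $g,g'$. Assume that
\[
|v-v'|\leq2r^2,\qquad\Ric(g')\geq-r^{-2}g'\qquad\text{on }U,
\]
and that every point of $U'$ is $r$-interior in $(U,g')$. Write $d=d_{U,g}$ and $d'=d_{U',g'}$. Then for each $x\in U'$ there is $y\in U$, such that for all $z\in U'$,
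\begin{equation}\label{expbound}
\fint_{B_{g'}(z,r)}\exp\Big(\frac{d(y,\cdot)}{C_2r}\Big)\leq C\exp\Big(\frac{Cd'(x,z)}{r}\Big).
\end{equation}
Here $C_2\geq n$ depends only on $n$.
\end{thm}

\begin{proof}
All balls, gradients and integrals below refer to $g'$. Let $S=\Tr_{g'}g$, and let $B$ be a ball of radius $s$ which is admissible for some point of $U'$.

We first prove a Morrey bound for $S$. The function $\psi=v-v'+2r^2$ takes values in $[0,4r^2]$, and $\Delta_{g'}\psi=S-n\geq-n$. Let $\zeta$ be a Lipschitz cutoff function supported in $4B$, equal to one on $2B$, with $|\nabla\zeta|\leq1/s$. Testing the inequality against $\zeta^2\psi$ gives
\[
\int\zeta^2|\nabla\psi|^2\leq C\int(\psi^2|\nabla\zeta|^2+\zeta^2\psi)\leq Cr^4s^{-2}\Vol(4B).
\]
Testing the equation against $\zeta^2$ then gives
\[
\int\zeta^2S\leq n\int\zeta^2+C\int\zeta|\nabla\zeta||\nabla\psi|\leq Cr^2s^{-2}\Vol(4B).
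\]
By Bishop-Gromov,
\begin{equation}\label{Morrey}
\fint_{2B}S\leq Cr^2s^{-2}.
\end{equation}

Since $g\leq Sg'$, the $g$-length of a curve is at most the integral of $\sqrt S$ with respect to $g'$-arclength. The segment inequality and (\ref{Morrey}) imply
\begin{equation}\label{L1}
\fint_B\fint_Bd(\cdot,\cdot)\leq Cs\fint_{2B}\sqrt S\leq Cr.
\end{equation}
Thus for any $y\in U$, the function $d(y,\cdot)$ has mean oscillation at most $Cr$ on all admissible balls. By the John-Nirenberg inequality, it remains to choose $y$ so that
\begin{equation}\label{means}
m(z):=\fint_{B_{g'}(z,r)}d(y,\cdot)\leq C\big(r+d'(x,z)\big)\qquad\text{for all }z\in U'.
\end{equation}

By (\ref{L1}) there is $y\in B_{g'}(x,r)$ with $m(x)\leq Cr$. If $d'(z_1,z_2)\leq r$, the two balls $B_{g'}(z_i,r)$ lie in $B_{g'}(z_1,2r)$. By Bishop-Gromov each fills a definite proportion of it, so (\ref{L1}) gives $|m(z_1)-m(z_2)|\leq Cr$. We obtain (\ref{means}) by cutting an almost minimizing path from $x$ to $z$ in $U'$ into pieces of length $r$.
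\end{proof}

We do not claim that $y$ is close to $x$ in the metric $g$. A $g'$-ball might contain a very thin subset which is far away for $g$. The mean value inequality makes such subsets harmless.

\begin{cor}\label{transfer}
In the situation of Theorem \ref{expint}, let $\xi$ be a $(p,0)$-form with constant coefficients. If $|\xi|_g^2\leq\exp(d(y,\cdot)/r)$ on $U$, then
\[
|\xi|_{g'}^2\leq C\exp\big(Cd'(x,\cdot)/r\big)\qquad\text{on }U'.
\]
In particular, $\sup_{U'}|\xi|_{g'}\leq C\sup_U|\xi|_g$.
\end{cor}

\begin{proof}
We may assume $\xi\neq0$. Let $q=1/(2C_2)$, so that $pq\leq1/2$, and put $\psi=|\xi|_{g'}^{2q}$. By (\ref{Bochner}), $\Delta_{g'}\psi\geq-r^{-2}\psi$. From $g\leq Sg'$ we have $|\xi|_{g'}^2\leq S^p|\xi|_g^2$, whence
\[
\psi\leq(1+S)^{1/2}\exp\Big(\frac{d(y,\cdot)}{2C_2r}\Big).
\]
Apply the mean value inequality on $B_{g'}(z,r)$, followed by Cauchy-Schwarz, (\ref{Morrey}) and (\ref{expbound}). This gives $\psi(z)\leq C\exp(Cd'(x,z)/r)$, as required. For the last assertion take $z=x$.
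\end{proof}

\subsection{Leaving the critical exponent}

As a first application, we improve (\ref{hyp}) by a power of $\rho$. For $u\in C^{1,\alpha}$ with $\alpha>1-2/n$ the conclusion is obvious, and this step can be skipped.

\begin{prop}\label{supercritical}
There is $\eps_1=\eps_1(n)\in(0,1/4]$ with the following property. In Setting \ref{Setting}, suppose $\Omega=B_3$ and $|\log f|\leq\eps_1$. Then there are $\beta\in(\beta_0,2)$ and $A,\rho_0>0$, such that on $B_{3/2}$,
\begin{equation}\label{modulus}
u_\rho-u\leq A\rho^\beta,\qquad|D^2u_\rho|\leq A\rho^{\beta-2}\qquad\text{for all }\rho\leq\rho_0.
\end{equation}
\end{prop}

\begin{proof}
Say that $(A,\rho_0)$ is \emph{valid} on $B_s$ if (\ref{modulus}) holds there with $\beta=\beta_0$. Here $3/2\leq s\leq2$ and $\rho_0\leq1/4$.

The first bound in (\ref{modulus}) almost implies the second. Indeed,
\[
u_\rho-u_{2\rho}=(u-u_{2\rho})*\chi_\rho-(u-u_\rho)*\chi_{2\rho}.
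\]
Suppose $u_\rho-u\leq a\rho^{\beta_0}$ on $B_{s+\rho_1}$ for all $\rho\leq\rho_1$. Differentiating this identity and summing over dyadic scales, we find that on $B_s$,
\begin{equation}\label{dyadic}
|D^2u_\rho|\leq Ca\rho^{\beta_0-2}+\sup_{\rho_1/2\leq t\leq\rho_1}|D^2u_t|\qquad\text{for }\rho\leq\rho_1.
\end{equation}
So by (\ref{hyp}), for every $A>0$ some pair $(A,\rho_0)$ is valid on $B_2$.

\medskip
\emph{Claim.} There are $A_1>0$ and $\theta_0\in(0,1)$ depending only on $n$, such that if $(A,\rho_0)$ is valid on $B_s$ and $A\leq A_1$, then $(A/2,\theta_0\rho_0)$ is valid on $B_{s-2R}$, where $R=A^{n/4}$.

\medskip
Granting this, start from $A$ so small that $\sum_j2(2^{-j}A)^{n/4}\leq1/2$. Then $(2^{-j}A,\theta_0^j\rho_0)$ is valid on $B_{3/2}$ for every $j$, and the Proposition follows.

To prove the Claim, write $\eps=\eps_1$, to be fixed below. Let $x\in B_{s-R}$ and $\rho\leq\rho_0$, and put
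\[
T=A\rho^{\beta_0},\qquad\Lambda=A\rho^{\beta_0-2}.
\]
The value of $\beta_0$ enters through the identity $T\Lambda^{n-1}=A^n$. By Prop. \ref{background}, the metric $g$ of $u_\rho$ has $\det g\geq1/2$. This forces $\Lambda\geq c$. For small $A$ it follows that
\[
\rho\leq CA^{n/2}\leq R/4,\qquad TR^{-2}=A^{n/2}\Lambda^{1-n}\leq\Lambda.
\]

Apply Lemma \ref{approx} on $B(x,R)$ with $w=u_\sigma$, where $\sigma=\eps^{1/\beta_0}\rho$. Call the resulting potential $v'$, and its metric $g'$. By (\ref{crude}), $g'\geq c(n,\eps)\Lambda^{1-n}I$ on $U=B(x,R/2)$. A path in $U$ of $g'$-length $1000\sqrt T$ thus has Euclidean length at most $C(n,\eps)A^{n/2}$. This is less than $R/8$ if $A\leq A_1(n,\eps)$. Since $|u_\rho-v'|\leq2T$, Cor. \ref{transfer} applies with $r=\sqrt T$ and $U'=B(x,R/4)$.

Let $\xi$ be the wedge product of all the $dz_k$ except $dz_i$. Then $|\xi|_g^2=g_{i\bar i}/\det g\leq C\Lambda$. Hence $g'_{i\bar i}=|\xi|_{g'}^2\det g'\leq C\Lambda$ on $U'$, with $C$ \emph{independent of $\eps$}. Using (\ref{mollify}) at the scale $t=\sqrt\eps\rho$, we get
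\[
u_t(x)-u(x)\leq4\eps T+C\Lambda t^2\leq C\eps T=C\eps^{1/n}At^{\beta_0}.
\]
This holds on $B_{s-R}$ for all $t\leq\sqrt\eps\rho_0$. By (\ref{dyadic}), on $B_{s-2R}$ we have
\[
|D^2u_t|\leq C\eps^{1/n}At^{\beta_0-2}+A(\sqrt\eps\rho_0/2)^{\beta_0-2}.
\]
Fix $\eps$ so that $C\eps^{1/n}\leq1/4$ in both estimates. Then choose $\theta_0\leq\sqrt\eps$ so that the last term is at most $\frac14At^{\beta_0-2}$ for $t\leq\theta_0\rho_0$. This proves the Claim.
\end{proof}

\subsection{Decay of distortion}

We now measure, in an affine invariant way, how far a metric is from being constant on its own balls. Regard $g^{-1}$ as a family of Hermitian forms on the constant $(1,0)$-forms. For a domain $U\subset\C^n$, we say that $(U,g)$ has \textbf{distortion at most $K$ at scale $r$} if for each $y\in U$ there is a constant positive Hermitian form $M$ with
\begin{equation}\label{distortion}
\det M\leq K,\qquad g^{-1}\leq\exp\big(d_{U,g}(y,\cdot)/r\big)M\quad\text{on }U.
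\end{equation}
The exponential weight is chosen so that Cor. \ref{transfer}, applied to all constant $(1,0)$-forms, immediately gives

\begin{cor}\label{transferdistortion}
In the situation of Theorem \ref{expint}, if $(U,g)$ has distortion at most $K$ at scale $r$, then $(U',g')$ has distortion at most $C_3K$ at scale $r/C_3$. Here $C_3\geq1$ depends only on $n$.
\end{cor}

So a change of metric costs a bounded factor. For a fixed metric, we can gain an arbitrarily large factor by going to a smaller scale. The argument is an intrinsic form of the Evans-Krylov method, close to the treatment of harmonic functions of linear growth in \cite{CCM}.

\begin{lem}\label{EK}
Suppose $\Ric(g)\geq-r^{-2}g$, the point $y$ is $r$-interior, and $g^{-1}\leq M$ on $B_g(y,r)$ for a constant form $M$. For $0<\tau<1$ there are $\theta_1=\theta_1(n,\tau)\in(0,1)$ and a constant form $M'\geq\tau M$, such that
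\[
g^{-1}\leq M'\quad\text{on }B_g(y,\theta_1r),\qquad\det M'\leq\sup_{B_g(y,r)}\det g^{-1}+2^n\tau\det M.
\]
\end{lem}

\begin{proof}
After a linear change of coordinates, $M=I$. Take a $\tau/4$-net $\xi_1,\dots,\xi_\nu$ in the unit sphere of constant $(1,0)$-forms. The functions $a_i=|\xi_i|_g^2$ take values in $(0,1]$, and $\Delta_ga_i\geq-r^{-2}$ by (\ref{Bochner}). Let $D_k=B_g(y,4^{-k}r)$ and $m_{i,k}=\sup_{D_k}a_i$. The weak Harnack inequality gives
\[
\fint_{D_{k+1}}(m_{i,k}-a_i)\leq C(m_{i,k}-m_{i,k+1}+16^{-k}).
\]
The sum of the right hand sides over all $i$ and $k$ is at most $C\nu$. Hence for some $k\leq k_0(n,\tau)$ there is a point $y'\in D_{k+1}$ with
\[
\sum_i\big(m_{i,k}-a_i(y')\big)\leq\tau/2.
\]
For $z\in D_k$, the Hermitian form $g^{-1}(z)-g^{-1}(y')$ has norm at most one, and is at most $\tau/2$ on the net. It is therefore at most $\tau I$. Take $\theta_1=4^{-k_0-1}$ and $M'=g^{-1}(y')+\tau I$. The eigenvalues of $g^{-1}(y')$ lie in $(0,1]$, so $\det M'\leq\det g^{-1}(y')+2^n\tau$.
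\end{proof}

\begin{prop}\label{decay}
Suppose $\Ric(g)\geq-r^{-2}g$ and $\det g\geq1/2$ on $U$, and $(U,g)$ has distortion at most $K$ at scale $r$. Let $U'\subset U$ be a domain consisting of $r$-interior points. Then for $0<\tau<1$, the pair $(U',g)$ has distortion at most $2+(2e)^n\tau K$ at scale $\theta_2r$, where $\theta_2=\theta_2(n,\tau)\in(0,1)$.
\end{prop}

\begin{proof}
Given $y\in U'$, take $M$ as in (\ref{distortion}), and write $d=d_{U,g}(y,\cdot)$. Since $g^{-1}\leq eM$ on $B_g(y,r)$, Lemma \ref{EK} gives $M'\geq\tau M$ with $\det M'\leq2+(2e)^n\tau K$, such that $g^{-1}\leq M'$ where $d<\theta_1r$. Where $d\geq\theta_1r$, we have
\[
g^{-1}\leq\tau^{-1}e^{d/r}M'\leq e^{d/(\theta_2r)}M',\qquad\theta_2^{-1}:=1+\theta_1^{-1}\log(1/\tau).
\]
It remains to note that $d\leq d_{U',g}(y,\cdot)$ on $U'$.
\end{proof}

\subsection{Flatness}

We finish by alternating Cor. \ref{transferdistortion} with Prop. \ref{decay}.

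\begin{proof}
(Thm. \ref{main}) Define dimensional constants $\tau_0$ and $\theta$ by
\[
(2e)^n\tau_0C_3=1/2,\qquad\theta=\theta_2(n,\tau_0)/C_3.
\]
Fix $x_0\in\Omega$ and $\eta>0$. Let $\eps\leq\min(\eps_1,\theta^2/2)$ be a number to be chosen at the end, depending only on $n$ and $\eta$. Take a ball around $x_0$ of radius less than $\eta$, on which $|\log(f/f(x_0))|\leq\eps$. After a translation, a dilation, and multiplication of $u$ by a constant, we may assume that this ball is $B_3$, that $x_0=0$, and that $|\log f|\leq\eps$.

\medskip
\emph{Step 1: the approximating metrics.} Let $\beta,A,\rho_0$ be given by Prop. \ref{supercritical}. Put $T_j=\theta^{2j}T_0$ with $T_0$ small, and define $\sigma_j\leq\rho_0$ by $A\sigma_j^\beta=\eps T_j$. Apply Lemma \ref{approx} on $B_1$ with $T=T_j$ and $w=u_{\sigma_j}$, to obtain potentials $v_j$ and metrics $g_j$. By (\ref{crude}) and (\ref{modulus}), on $B_{1/2}$ we have
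\[
g_j\geq\lambda_jI,\qquad\lambda_j=c(A\sigma_j^{\beta-2})^{1-n}.
\]
Let $\ell_j=2000(T_j/\lambda_j)^{1/2}$. A path in $B_{1/2}$ of $g_j$-length $1000\sqrt{T_j}$ has Euclidean length at most $\ell_j/2$. Now
\[
\ell_j^2=C\eps^{-1}A^n\sigma_j^{n(\beta-\beta_0)},
\]
and $\beta>\beta_0$. So we can choose $T_0$ such that $\sum_j\ell_j\leq1/8$. Define radii $s_j\geq1/4$ by $s_0=1/2$ and $s_{j+1}=s_j-2\ell_{j+1}$.

\medskip
\emph{Step 2: the distortion becomes bounded.} Let $K_0=\lambda_0^{-n}$ and $K_{j+1}=2+K_j/2$. We claim that $(B_{s_j},g_j)$ has distortion at most $K_j$ at scale $\sqrt{T_{j+1}}$.

For $j=0$, take $M=\lambda_0^{-1}I$. Assume the claim for $j$, and put $r=\sqrt{T_{j+1}}$. Then $\Ric(g_{j+1})\geq-r^{-2}g_{j+1}$, and
\[
|v_j-v_{j+1}|\leq4\eps T_j=4\eps\theta^{-2}r^2\leq2r^2.
\]
All points of $U'=B_{s_j-\ell_{j+1}}$ are $r$-interior in $(B_{s_j},g_{j+1})$. By Cor. \ref{transferdistortion}, $(U',g_{j+1})$ has distortion at most $C_3K_j$ at scale $r/C_3$. Likewise, all points of $B_{s_{j+1}}$ are $r$-interior in $(U',g_{j+1})$. We apply Prop. \ref{decay} at scale $r/C_3$, with $\tau=\tau_0$. It shows that $(B_{s_{j+1}},g_{j+1})$ has distortion at most $2+K_j/2$ at scale $\theta r=\sqrt{T_{j+2}}$. This proves the claim.

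\medskip
\emph{Step 3: conclusion.} Since $K_j\to4$, we can fix $j$ with $K_j\leq5$. Write $v=v_j$, $g=g_j$ and $r=\theta\sqrt{T_j}$. The origin is $r$-interior in $(B_{s_j},g)$, and on $B_g(0,r)$ we have $g^{-1}\leq eM$ with $\det M\leq5$. Apply Lemma \ref{EK} once more, with a small $\tau$. On $B_g(0,\theta_1r)$ we obtain
\[
g^{-1}\leq M',\qquad\det M'\leq e^{2\eps}+C\tau,\qquad\det g^{-1}\geq e^{-2\eps}.
\]
The eigenvalues of $g^{-1}$ relative to $M'$ are thus at most one, and their product is at least $1-C(\eps+\tau)$. Let $G=(M')^{-1}$, a constant K\"ahler metric. For small $\eps$ and $\tau$,
\[
G\leq g\leq\big(1+C(\eps+\tau)\big)G\leq2G\qquad\text{on }B_g(0,\theta_1r).
\]
Put $s=\theta_1r/4$, and choose a complex linear map $L$ with $|Lz|_G=s|z|$. Following rays from the origin, we see that $L(B_2)\subset B_g(0,\theta_1r)\subset B_{1/2}$. So the function
\[
\psi=s^{-2}v\circ L-|z|^2
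\]
satisfies $|\partial\bar\partial\psi|\leq C(\eps+\tau)$ on $B_2$.

The Poincar\'e lemma and H\"ormander's $L^2$ estimate on the ball give a real function $\psi'$ with $\partial\bar\partial\psi'=\partial\bar\partial\psi$ and $\|\psi'\|_{L^2(B_2)}\leq C(\eps+\tau)$. The interior estimate for the Laplacian then gives $|\psi'|\leq C(\eps+\tau)$ on $B_1$. Let $h=\psi-\psi'$, which is pluriharmonic, and let $\tilde u=s^{-2}u\circ L-h$. Using $|u-v|\leq2\eps T_j$ and $|\log(f/\det g)|\leq3\eps$, we conclude that on $B_1$,
\[
\big|\tilde u-|z|^2\big|\leq C(\eps+\tau)+\frac{32\eps}{\theta^2\,\theta_1(n,\tau)^2},\qquad|\det(\tilde u_{i\bar j})-1|\leq C(\eps+\tau).
\]
Choosing first $\tau$ and then $\eps$ small in terms of $n$ and $\eta$, we obtain (\ref{flat}).
\end{proof}

\end{document}
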